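\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tE}{\widetilde E}
\newcommand{\um}{\underline{\mu}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sF}{\mathsf F}
\newcommand{\cS}{\mathcal S}

\title[Blowup at infinity]{Blowup at infinity for 2D quasilinear waves\\ with the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small compactly supported solutions of two-dimensional quasilinear wave equations with a quadratic null form are global, and their highest norm stays bounded. We show that blowup at infinity, in the sense of Alinhac, does occur for these equations once the data are not small. Unless the equation is linear or totally linearly degenerate, it has global smooth solutions with compactly supported data such that $\|\pa^2u\|_\infty\sim t^{1/2}$ and $\|\pa^{m+1}u\|_2\sim t^{3(m-1)/2}$ for all $m\ge2$. They form a shock exactly at null infinity. For strong null forms we prove, without any symmetry, that such solutions make up a codimension one threshold between scattering and shock formation in finite time, and we find the scaling laws on both sides.
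\end{abstract}

\maketitle

\section{Introduction}

Write $\square=\pa_t^2-\Delta$ on $\R^{1+2}$ and $\pa_0=\pa_t$. This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
\square u=Q(u,u):=g^{kij}\pa_ku\,\pa_{ij}u,\qquad t>2,\quad x\in\R^2,\\
(u,\pa_tu)|_{t=2}=f\in\mathcal D.
\end{cases}
\end{equation}
Here $g^{kij}=g^{kji}$ are constants, $i,j,k$ are summed over $0,1,2$, and $\mathcal D$ is the Fr\'echet space of pairs of smooth functions supported in $\{|x|\le1\}$. Let $\eta=\operatorname{diag}(1,-1,-1)$. We assume the null condition: the cubic form defined by $g$ vanishes on the light cone. Equivalently, for some $c\in\R^3$,
\begin{equation}\label{null}
g^{kij}\xi_k\xi_i\xi_j=(c\cdot\xi)\,\eta(\xi,\xi),\qquad\forall\,\xi\in\R^3 .
\end{equation}
With $\Gamma=\{\pa_t,\pa_1,\pa_2,\pa_\theta,t\pa_t+r\pa_r\}$, put
\[
E_m(t)=\sum_{|\alpha|\le m}\|\pa\Gamma^\alpha u(t)\|_2^2 .
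\]

Alinhac \cite{A01} proved that small data give global solutions of \eqref{eq}, with a bound for the top energy that grows like a power of $t$. For related equations in three dimensions he conjectured that such growth really takes place, and called it blowup at infinity \cite{A03}. Deng and Pusateri \cite{DP} confirmed this for a class of equations satisfying only the weak null condition. See also Keir's example of shock formation at infinity \cite[Appendix C]{K} and the semilinear system in \cite{DMMY}. In these works the growth comes from a resonant quadratic term, which is exactly what the null condition removes.

For \eqref{eq} the known results point the other way. Cai, Lei and Masmoudi \cite{CLM} proved that the top energy of small solutions is bounded when the null form is of a strong type. Dong, LeFloch and Lei \cite{DLL} obtained this under \eqref{null} alone. Li \cite{L} did so without Lorentz boosts: if $m\ge5$ and $f$ is small in $H^{m+1}\times H^m$, then $\sup_tE_m<\infty$. For large data, null conditions do not prevent shocks in finite time; see \cite{MY,DXY} for short pulses. To our knowledge, no global solution of \eqref{eq}--\eqref{null} with smooth compactly supported data and unbounded norms was known, and the transition from the first regime to the second had not been described.

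We show that blowup at infinity is what happens at this transition. Call the equation \emph{exceptional} if $c=0$, or if $g^{kij}=b^k\eta^{ij}$ for some $b$. In the first case it is totally linearly degenerate. In the second it reads $(1-b\cdot\pa u)\square u=0$. These are two subspaces, of dimensions $8$ and $3$, in the $11$-dimensional space of coefficients satisfying the null condition.

\begin{thm}\label{T1}
Assume \eqref{null} and that the equation is not exceptional. There is a smooth curve $\lambda\mapsto f^\lambda\in\mathcal D$, $|\lambda|\le\lambda_0$, whose solutions behave as follows, with $\nu=\lambda$ and with constants independent of $t$ and $\lambda$.
\begin{itemize}
\item[(i)] If $\nu\ge0$, then $u$ is global and smooth, $\|\pa u\|_\infty\lesssim t^{-1/2}$, and $u$ scatters to a free wave in $\dot H^1\times L^2$. With $\Lambda=\min\{t,1/\nu\}$,
\begin{equation}\label{rates}
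\begin{gathered}
\|\pa^2u\|_\infty\sim t^{-1/2}\Lambda,\qquad \|\pa^2u\|_2^2\sim E_1\sim\log\Lambda,\\
\|\pa^{m+1}u\|_2^2\sim E_m\sim\Lambda^{3(m-1)}\qquad\text{for every }m\ge2 .
\end{gathered}
\end{equation}
Thus all $E_m$ are bounded if $\nu>0$. If $\nu=0$, then $\Lambda=t$ and $u$ blows up at infinity.
\item[(ii)] If $\nu<0$, then the lifespan $T$ is finite and $T\sim1/|\nu|$. As $t\uparrow T$, $\pa u$ stays bounded and $\|\pa^2u\|_\infty\to\infty$.
\end{itemize}
\end{thm}

The second theorem shows that this picture is stable for the strong null forms
\begin{equation}\label{strong}
\square u=a\cdot\pa\bigl(|\pa_tu|^2-|\nabla u|^2\bigr)+(b\cdot\pa u)\square u,\qquad a\ne0,\quad c=2a+b\ne0 .
\end{equation}
The case $b=0$ is the class of \cite{CLM}, and contains the model $\square u=\pa_t(|\pa_tu|^2-|\nabla u|^2)$. The case $b=a$ is the class of fully symmetric $g^{kij}$ studied by Zha \cite{Z}.

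\begin{thm}\label{T2}
For \eqref{strong}, the curve in Theorem \ref{T1} can be chosen with the following property. There are a neighborhood $\mathcal O$ of $0$ in $\mathcal D$ and a continuous function $\lambda_*:\mathcal O\to(-\lambda_0,\lambda_0)$, with $\lambda_*(0)=0$, such that for each $h\in\mathcal O$ the solutions with data $f^\lambda+h$, $|\lambda|\le\lambda_0$, satisfy \textup{(i)} and \textup{(ii)} with $\nu=\lambda-\lambda_*(h)$.
\end{thm}

\begin{rem}
Theorem \ref{T2} classifies all data near $f^0$. Those with bounded energies form an open set, and so do those which produce a shock. The rest is the common boundary of the two sets, and there the solution blows up at infinity with the same rates. Every path near $f^0$ from one set to the other meets this boundary.
\end{rem}

\begin{rem}
The data can be taken with $\|\pa u(2)\|_{L^2\cap L^\infty}$ arbitrarily small. They cannot be small in $H^6\times H^5$, by \cite{L}. We make no claim for equations with $c=0$, and we do not know whether Theorem \ref{T2} holds outside the class \eqref{strong}.
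\end{rem}

The proofs have four main steps.

Step 1. The blowup system at null infinity. We use Alinhac's blowup system \cite{A99}, in the variables $\sigma=r^{-1/2}$, $\theta$ and an optical function $q$. The null condition makes it regular at $\sigma=0$. Let $\mu=1/\pa_tq$ be the inverse density of the characteristics, as in \cite{C}. It satisfies
\[
L\mu+\beta\mu=\sigma\gamma,\qquad L=\pa_\sigma+\cdots,
\]
and $\gamma$ is nonzero for suitable waves unless the equation is exceptional. So the characteristics keep converging for all time, but by a finite total amount. If this amount is exactly what a shock requires, then $\min\mu\sim1/t$, which leads to \eqref{rates}.

Step 2. A Goursat problem. We prescribe at $\sigma=0$ a radiation field with a vertical tangent, and zero on the outer light cone. Solving from infinity is a known device \cite{LS}, but backward evolution does not preserve compact support. We therefore solve sideways, in a space of functions analytic in $(\sigma,\theta)$ and smooth in $q$. The norms are majorants of the type used by Wagschal \cite{W}. The interior of the cone is then filled with a small solution. This gives Theorem \ref{T1}.

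Step 3. Energy estimates for smooth perturbations. For \eqref{strong}, the change of coordinates $x\mapsto x+a\,u(x)$ removes the quadratic terms. We estimate the resulting blowup system using good unknowns in the sense of \cite{A89}. No derivative is lost, as in the first order approach of \cite{SV} to Euler shocks. As in \cite{C}, the top energy may grow like a negative power of $\min\mu$. The point is that the power does not depend on the number of derivatives.

Step 4. Interpolation. At intermediate orders the power is then as small as we like. It can be integrated along the characteristics, up to the shock or up to infinity. Differentiating also in $\lambda$ shows that $\min\mu$ is strictly increasing in $\lambda$, which gives Theorem \ref{T2}.

Section 2 contains the reduction and some auxiliary lemmas. Theorem \ref{T1} is proved in Section 3, and Theorem \ref{T2} in Sections 4 and 5.

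\section{Preliminaries}

\subsection*{Notation}
We write $X\lesssim Y$ if $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. Indices $l,n$ are summed over $1,2$. Put
\begin{gather*}
\sigma=r^{-1/2},\qquad\rho=t-r,\qquad Y_1=\pa_\theta,\qquad Y_2=-\tfrac12\sigma\pa_\sigma,\\
\omega=(1,-\cos\theta,-\sin\theta),\qquad e^1=(0,-\sin\theta,\cos\theta),\qquad e^2=(0,\cos\theta,\sin\theta).
\end{gather*}
Let $\tG$ consist of $\Gamma$ and the two boosts. In the coordinates $(\sigma,\rho,\theta)$,
\begin{equation}\label{fields}
\pa_i=\omega_i\pa_\rho+\sigma^2e^l_iY_l,\quad t\pa_t+r\pa_r=\rho\pa_\rho+Y_2,\quad x_i\pa_t+t\pa_i=\rho\omega_i\pa_\rho+(1+\sigma^2\rho)e_i^lY_l .
\end{equation}

We shall construct solutions for $t\ge T_0$, with $T_0$ large, supported in $\{|x|\le t\}$. The function $T_0^{-1}u(T_0(t-1),T_0x)$ then solves \eqref{eq} with data in $\mathcal D$. This rescaling does not change the form of (i) and (ii).

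It is convenient to consider, more generally, equations
\begin{equation}\label{geq}
G^{ij}(\pa u)\pa_{ij}u=0,\qquad G(0)=\eta,\qquad G(p)(p,p)=0\ \text{ whenever }\eta(p,p)=0,
\end{equation}
where $G$ is smooth and symmetric near $p=0$. Equation \eqref{eq} is the case $G^{ij}=\eta^{ij}-g^{kij}p_k$. We call \eqref{geq} \emph{cubic} if $G=\eta+O(|p|^2)$.

\begin{lem}[The equation near null infinity]\label{Lred}
Let $u=\sigma W$, $V=\pa_\rho W$ and $P_l=Y_lW$. Then
\begin{equation}\label{red}
-\sigma^{-4}G^{ij}\pa_{ij}u=V_\sigma+\sA V_\rho+\sB^lY_lV+\sC^{ln}Y_lP_n+\sF,
\end{equation}
where $\sA,\sB,\sC,\sF$ are functions of $(\sigma,\theta,W,V,P)$, smooth up to $\sigma=0$. The matrix $\sC$ is symmetric, $\sC^{ln}=\sigma\delta^{ln}+O(\sigma^2)$, and $\sA=\sF=0$ when $W=V=P=0$. In the cubic case all four are divisible by $\sigma$. For \eqref{eq} they are polynomials in $\sigma,\cos\theta,\sin\theta,W,V,P$, and
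\begin{equation}\label{Aform}
\sA=H_lP_l-\tfrac12H_2W,\qquad H_l(\theta)=g^{kij}e^l_k\omega_i\omega_j .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{fields},
\begin{align}
p=\pa u&=\sigma V\omega+\sigma^3\bigl(P_le^l-\tfrac12We^2\bigr),\label{p}\\
\sigma^{-1}\pa_{ij}u&=\omega_i\omega_jV_\rho+\sigma^2(\omega_ie_j^l+e_i^l\omega_j)Y_lV+\sigma^4e_i^le_j^nY_lP_n+\sigma^2R_{ij}.\notag
\end{align}
Here $R_{ij}=-V(e^1_ie^1_j+\frac12\omega_ie^2_j+\frac12e^2_i\omega_j)+\sigma^2R'_{ij}$, with $R'$ linear in $(W,P)$. We have $\eta(\omega,e^1)=0$, $\eta(\omega,e^2)=1$ and $\eta(e^l,e^n)=-\delta^{ln}$. Hence $\eta^{ij}R_{ij}=O(\sigma^2)$, and \eqref{red} holds with
\[
\sA=-\sigma^{-3}G(\omega,\omega),\quad\sB^l=-2\sigma^{-1}(G-\eta)(\omega,e^l),\quad\sC^{ln}=-\sigma G(e^l,e^n),\quad\sF=-\sigma^{-1}G^{ij}R_{ij}.
\]
By \eqref{geq}, $G(\sigma V\omega)(\omega,\omega)=0$. So \eqref{p} gives $G(p)(\omega,\omega)=O(\sigma^3)$, and $O(\sigma^4)$ in the cubic case. The remaining claims are read off from these formulas.
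\end{proof}

Now substitute $\rho=\phi(\sigma,q,\theta)$ and put $\mu=\phi_q$. From here on $\pa_\sigma$ and $Y_l$ are taken at fixed $q$. Where $\mu>0$,
\begin{equation}\label{xi}
\pa_i=\mu^{-1}\xi_i\pa_q+\sigma^2e_i^lY_l,\qquad\xi=\omega-\sigma^2e^lY_l\phi .
\end{equation}
The \emph{blowup system} is
\begin{align}
&\phi_\sigma+\sB^lY_l\phi-\sC^{ln}Y_l\phi Y_n\phi=\sA,\label{E}\\
&V_\sigma+\sB^lY_lV+\sC^{ln}(Y_lP_n-Y_l\phi Y_nV)+\sF=0,\label{R}\\
&W_q=\mu V,\qquad P_l=Y_lW-VY_l\phi .\label{Wq}
\end{align}
From \eqref{Wq} we get
\begin{equation}\label{Pq}
\pa_qP_l=\mu Y_lV-V_qY_l\phi .
\end{equation}

\begin{lem}[The blowup system]\label{Lblow}
Assume \eqref{Wq}. Where $\mu>0$, the equations \eqref{E} and \eqref{R} hold if and only if $u=\sigma W$ solves \eqref{geq} and $q$ is an optical function, that is, $G(\pa u)(\pa q,\pa q)=0$. Every solution of the blowup system satisfies
\begin{equation}\label{mu}
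L\mu+\beta\mu=\sigma\gamma,\qquad L=\pa_\sigma+(\sB^l-2\sC^{ln}Y_n\phi)Y_l,
\end{equation}
where $\beta$ is a smooth function of $(\sigma,\theta,W,V,P,Y\phi,YV)$. For \eqref{eq},
\begin{equation}\label{gamma}
\gamma=V_q\,(c\cdot\xi)\,(\phi_\sigma-\sigma|Y\phi|^2).
\end{equation}
In the cubic case $\beta$ is divisible by $\sigma$, and $\gamma$ is a smooth function of $(\sigma,\theta,W,V,P,Y\phi,V_q)$.
\end{lem}

\begin{proof}
Let $\mathcal E$ and $\mathcal R$ be the left side minus the right side in \eqref{E} and \eqref{R}. Expanding gives $\sigma^3\mathcal E=G(p)(\xi,\xi)$. By the chain rule and \eqref{Pq}, the right side of \eqref{red} equals $\mathcal R-\mu^{-1}V_q\mathcal E$. This proves the first claim.

By \eqref{p} and \eqref{Pq}, $\pa_qp=\sigma V_q\xi+\sigma^3\mu(e^lY_lV-\frac12Ve^2)$. Thus $\pa_q\mathcal E=0$ is \eqref{mu}, with
\[
\beta=\bigl(e^l_kY_lV-\tfrac12Ve^2_k\bigr)\pa_{p_k}G(\xi,\xi),\qquad\gamma=-\sigma^{-3}V_q\,\mathcal G(p,\xi),\qquad\mathcal G(p,\xi)=\xi_k\pa_{p_k}G(\xi,\xi).
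\]
For \eqref{eq} we have $\mathcal G=-(c\cdot\xi)\eta(\xi,\xi)$ and $\eta(\xi,\xi)=\sigma^3(\phi_\sigma-\sigma|Y\phi|^2)$. In the cubic case, differentiating $G(\tau\omega)(\omega,\omega)=0$ in $\tau$ gives $\mathcal G(\sigma V\omega,\omega)=0$. Hence $\mathcal G(p,\xi)=O(|p-\sigma V\omega|+|p||\xi-\omega|)=O(\sigma^3)$.
\end{proof}

A \emph{slab solution} is a smooth solution of the blowup system for $q\le3$, with $\phi=q$ and $W=V=0$ for $q\le0$. The \emph{slab} is the set $0\le q\le3$. We write $Z=(\pa_q,Y_1,Y_2)$, and $|F|_k$ for the supremum over the slab of $|Z^\alpha F|$, $|\alpha|\le k$. These three fields commute. If $|\phi|_1\lesssim1$ and $t$ is large, then each slice $t=\sigma^{-2}+\phi=\mathrm{const}$ is a graph over $(q,\theta)$. If also $\mu>0$ on the slice, then
\begin{equation}\label{area}
\sigma\sim t^{-1/2},\qquad-dr/dq\sim\mu,\qquad dx\sim t\mu\,dq\,d\theta .
\end{equation}

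The next lemma is Alinhac's small data theorem with a source term. We include the proof, which is his ghost weight argument \cite{A01}. Put $\tE_N=\sum_{|\alpha|\le N}\|\pa\tG^\alpha w\|_2^2$.

\begin{lem}[Small solutions with a source]\label{Lsmall}
Let $2\le T_1<T\le\infty$. Consider $\square w=Q(w,w)+F$ on $[T_1,T)$, where $F$ and the data are smooth and supported in $\{|x|\le t\}$. Put $\mathcal F_N=\sum_{|\alpha|\le N}\int_{T_1}^T\|\tG^\alpha F\|_2\,dt$. If $\epsilon=\tE_8(T_1)^{1/2}+\mathcal F_8$ is smaller than a constant depending only on $g$, then $w$ exists on $[T_1,T)$ and
\[
\tE_7(t)+(T_1/t)^{1/2}\tE_8(t)\lesssim\epsilon^2 .
\]
If all $\mathcal F_N$ are finite, then all $\tE_N$ are bounded.
\end{lem}

\begin{proof}
Let $\bar\pa_i=\pa_i-\omega_i\pa_t$. We use the following standard facts \cite[Chapter 6]{H}, for functions supported in $\{|x|\le t\}$:
\begin{gather*}
t|\bar\pa v|+\langle\rho\rangle|\pa v|\lesssim|\tG v|,\qquad\|\langle\rho\rangle^{-1}v\|_2\lesssim\|\pa v\|_2,\qquad|Q(v,w)|\lesssim|\bar\pa v||\pa^2w|+|\pa v||\bar\pa\pa w|,\\
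|\pa\tG^\alpha w|+\langle\rho\rangle^{-1}|\tG^\alpha w|\lesssim t^{-1/2}\langle\rho\rangle^{-1/2}\tE_{|\alpha|+2}^{1/2}.
\end{gather*}
They give, for any null form $Q'$ and $|\alpha_1|,|\alpha_2|\le N-1$, $|\alpha_1|+|\alpha_2|\le N$,
\begin{equation}\label{lowerQ}
\|Q'(\tG^{\alpha_1}w,\tG^{\alpha_2}w)\|_2\le C_Nt^{-3/2}\tE_{\lfloor N/2\rfloor+3}^{1/2}\tE_N^{1/2}.
\end{equation}
Commutation with $\tG$ preserves null forms. So $v=\tG^\alpha w$, $1\le|\alpha|\le N$, solves $G^{ij}(\pa w)\pa_{ij}v=Q(v,w)$, up to terms of the form \eqref{lowerQ} and terms $\tG^{\alpha'}F$. For $\alpha=0$ the right side is just $F$.

Assume $\tE_7^{1/2}\le\epsilon'$, with $\epsilon'$ small. Multiply by $e^{\kappa(\rho)}\pa_tv$, where $\kappa'=-\langle\rho\rangle^{-3/2}$, and integrate. The flat part gives the time derivative of the energy plus $\frac12\int e^\kappa|\kappa'||\bar\pa v|^2$. By the null condition, $Q(v,w)\pa_tv$ and the terms in which a derivative falls on $G$ or on the weight are bounded by
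\[
(|\bar\pa\pa w|+|\kappa'||\bar\pa w|)|\pa v|^2+(|\pa^2w|+|\kappa'||\pa w|)|\bar\pa v||\pa v|\lesssim\epsilon'\bigl(|\kappa'||\bar\pa v|^2+t^{-1}|\pa v|^2\bigr).
\]
The constant here does not depend on $N$. If $\tE_{\lfloor N/2\rfloor+3}$ is bounded, Gronwall's inequality gives
\[
\tE_N(t)\le C_N\bigl(\tE_N(T_1)+\mathcal F_N^2\bigr)(t/T_1)^{1/2}.
\]
The flat energy inequality and \eqref{lowerQ} then bound $\tE_{N-1}$, since $t^{-3/2}t^{1/4}$ is integrable. For $N=8$ this gives $\tE_7\lesssim\epsilon^2$ and closes the bootstrap. For $N\ge9$ we have $\lfloor N/2\rfloor+3\le N-2$, and the last claim follows by induction.
\end{proof}

\begin{lem}[Cutting off a slab solution]\label{Lcut}
Let $u$ be given by a slab solution for \eqref{eq}, with $|(\phi,W,V)|_{N+6}\lesssim1$, and with $\mu\ge\frac12$ for $2\le q\le3$. Let $\chi(q)$ be smooth. Then on $2\le q\le3$ the function $F=\square(\chi u)-Q(\chi u,\chi u)$ satisfies $|\tG^\alpha F|\lesssim t^{-2}$ for $|\alpha|\le N$. In particular its $L^2_x$ norms on this set are $O(t^{-3/2})$.
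\end{lem}

\begin{proof}
By \eqref{E} and \eqref{R}, $\phi_\sigma$ and $V_\sigma$ have bounded $Z$-derivatives. So has $W_\sigma=\int_0^q(\mu V)_\sigma\,dq'$. Apply \eqref{red} to $\chi W$, and use \eqref{fields} and \eqref{xi}.
\end{proof}

\begin{lem}[Growth rates]\label{Lgrow}
Let $u$ solve \eqref{eq} for $t\ge T_0$. Suppose that it is given for $q\le3$ by a slab solution with all $|(\phi,W,V)|_k$ finite. Suppose that inside the surface $q=5/2$ it equals a function $w$, supported in $\{|x|\le t\}$, with all $\tE_N$ bounded. Let $\nu\ge0$, $0<q_*<2$ and
\[
d^2=\sigma^2+\nu+|q-q_*|^2+|\theta-\theta_*|^2 .
\]
Assume that $\mu\sim d^2$ and $|Z\mu|\lesssim d$ in the slab, that $|V_q|\gtrsim1$ in a fixed neighborhood of $(q_*,\theta_*)$, and that $T_0^{-1}+\nu$ is small. Then conclusion \textup{(i)} of Theorem \ref{T1} holds.
\end{lem}

\begin{proof}
The part inside $q=5/2$ contributes $O(1)$ to $E_m$, $O(t^{-1/2})$ to $|\pa u|+|\pa^2u|$, and $O(t^{-3/2})$ to $\|Q(u,u)\|_2$. We turn to the slab, where $\sigma^2+\nu\sim\Lambda^{-1}$.

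\emph{Upper bounds.} Say that $F\in S^k$ if $|Z^\alpha F|\lesssim d^{k-|\alpha|}$ for all $\alpha$. Then $\mu\in S^2$ and $\mu^{-1}\in S^{-2}$. By \eqref{fields} and \eqref{xi}, each $\tG$ maps $S^k$ to $S^{k-3}$, and it maps functions with bounded $Z$-derivatives to $S^{-2}$. By \eqref{p}, $\sigma^{-1}\pa u$ has bounded $Z$-derivatives. Hence
\[
|\pa u|\lesssim\sigma,\qquad|\tG^\alpha\pa u|\lesssim\sigma d^{1-3|\alpha|}\quad(|\alpha|\ge1).
\]
By \eqref{area}, $E_m\lesssim1+\iint d^{4-6m}\,dq\,d\theta$. This gives all upper bounds in \eqref{rates}. Also $|\tG u|\lesssim\sigma$. The estimate for null forms then gives $\|Q(u,u)\|_2\lesssim t^{-3/2}(\log t)^{1/2}$, which is integrable. So $u$ scatters in the energy space.

\emph{Lower bounds.} We have $\pa_tu=\sigma V$ and $\pa_t^2u=\sigma V_q/\mu$. This gives the lower bounds for $\pa^2u$ in $L^\infty$ and in $L^2$. Let $m\ge2$. Fix $t$ and $\theta$ with $|\theta-\theta_*|\le\Lambda^{-1/2}$, and consider $F(r)=\pa_tu$. At the point $r_*$ where $q=q_*$, we have $|F'|\gtrsim\sigma\Lambda$. On $I=[r_*,r_*+\ell]$ the variable $q$ changes by $O(\ell^{1/3})$, because $\mu\gtrsim|q-q_*|^2$. So the oscillation of $F$ on $I$ is $O(\sigma\ell^{1/3})$. Now
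\[
\|F'\|_{L^\infty(I)}\lesssim\ell^{-1}\operatorname{osc}_IF+\ell^{m-3/2}\|F^{(m)}\|_{L^2(I)}.
\]
Take $\ell=K\Lambda^{-3/2}$ with a large constant $K$. The first term on the right is $O(K^{-2/3}\sigma\Lambda)$ and is absorbed. Hence $\|F^{(m)}\|_{L^2(I)}^2\gtrsim\sigma^2\Lambda^{3m-5/2}$. Multiplying by $r$ and integrating in $\theta$ gives $\|\pa_r^m\pa_tu\|_2^2\gtrsim\Lambda^{3m-3}$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{The profile at infinity}
The function $c\cdot\omega$ is not identically zero. Neither is $(H_1,H_2)$. Otherwise \eqref{null} would give $g^{kij}\omega_i\omega_j=0$ for all $k$ and $\theta$, and so $g^{kij}=b^k\eta^{ij}$. These are trigonometric polynomials, so we can fix $\theta_*$ at which $c\cdot\omega\ne0$ and $(H_1,H_2)\ne0$. Choose a trigonometric polynomial $y$ with
\[
y(\theta_*)=1,\qquad H_*:=\bigl(H_1y'-\tfrac12H_2\bigr)(\theta_*)\ne0 .
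\]
Choose $\psi\in C_c^\infty((0,2))$ with $0\le\psi\le1$, equal to $1$ only at $q=1$, and with $\psi''(1)<0$. Choose $v_0\in C_c^\infty((0,2))$ such that
\[
\int_0^2v_0=\int_0^2v_0\psi=0,\qquad\int_0^1v_0(1-\psi)=1,\qquad v_0'(1)=\operatorname{sgn}\bigl(H_*\,c\cdot\omega(\theta_*)\bigr).
\]
This is possible since the four functionals are linearly independent. For $|\lambda|\le1$ define
\begin{equation}\label{prof}
\mu_0=1-(1-\lambda)\psi(q)\cos(\theta-\theta_*),\quad\phi_0=\int_0^q\mu_0,\quad V_0=v_0(q)y(\theta),\quad W_0=\int_0^q\mu_0V_0 .
\end{equation}
For $q\ge2$ we have $\mu_0=1$ and $V_0=W_0=0$. For small $|\lambda|$,
\begin{equation}\label{mu0}
\mu_0-\lambda\sim|q-1|^2+|\theta-\theta_*|^2\qquad\text{on the slab.}
\end{equation}

\subsection{The Goursat problem}

\begin{lem}\label{LCK}
There is $\sigma_0>0$ such that, for $|\lambda|\le1$, equation \eqref{eq} has a slab solution on $0\le\sigma\le\sigma_0$ with $(\phi,W,V)=(\phi_0,W_0,V_0)$ at $\sigma=0$. It is smooth in $(\sigma,q,\theta,\lambda)$ up to $\sigma=0$.
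\end{lem}

\begin{proof}
For a series $F=\sum_jF_j(q,\theta)\sigma^j/j!$, a number $0<\delta\le1$ and $\iota\in\{0,1\}$, put
\[
\|F\|_{(\iota)}=\sum_{j,k\ge0}\frac{\delta^j}{(j+k+\iota)!}\sup_{0\le q\le3,\ \theta}e^{-q(j+k)}|\pa_\theta^kF_j| .
\]
Let $I_\sigma$ and $I_q$ denote integration from $0$ in $\sigma$ and in $q$. With constants independent of $\delta$,
\begin{equation}\label{alg}
\begin{gathered}
\|FF'\|_{(\iota)}\le\|F\|_{(0)}\|F'\|_{(\iota)},\qquad\|I_\sigma F\|_{(0)}\le\delta\|F\|_{(1)},\qquad\|F\|_{(1)}+\|Y_lF\|_{(1)}\lesssim\|F\|_{(0)},\\
\|I_qF\|_{(0)}+\|Y_lI_qF\|_{(0)}\lesssim\|F\|_{(0)} .
\end{gathered}
\end{equation}
The first inequality follows from the Leibniz rule and $\binom j{j_1}\binom k{k_1}\le\binom{j+k}{j_1+k_1}$. The second and third follow by shifting indices, since $Y_2$ multiplies $F_j$ by $-j/2$. For the last, use in addition $\int_0^qe^{q'(j+k)}dq'\lesssim e^{q(j+k)}/(j+k+1)$.

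The unknown is $X=(\mu-1,V_q)$, which vanishes for $q\le0$. It determines
\[
\phi=q+I_qX_1,\qquad V=I_qX_2,\qquad W=I_q(\mu V),\qquad P_l=I_q(\mu Y_lV-V_qY_l\phi),
\]
and then \eqref{Wq} holds. Write \eqref{E} and \eqref{R} as $\pa_\sigma(\phi,V)=\mathcal N$. By Lemma \ref{Lred}, $\mathcal N$ is a polynomial in $\sigma,\cos\theta,\sin\theta$ and
\[
W,\quad V,\quad P,\quad Y\phi,\quad YV,\quad YP .
\]
By \eqref{alg}, these six quantities are bounded polynomial functions of $X$ in the norm $\|\cdot\|_{(0)}$. Their $q$-derivatives are
\[
\mu V,\quad X_2,\quad\mu YV-X_2Y\phi,\quad YX_1,\quad YX_2,\quad Y(\mu YV-X_2Y\phi),
\]
which are bounded polynomial functions of $X$ in the norm $\|\cdot\|_{(1)}$. By the chain rule, $X\mapsto\pa_q\mathcal N$ is a bounded polynomial map from $\|\cdot\|_{(0)}$ to $\|\cdot\|_{(1)}$, uniformly in $\delta$.

Let $X_0=(\mu_0-1,\pa_qV_0)$ and $R=2+\sup_\lambda\|X_0\|_{(0)}$. This number is finite and independent of $\delta$. For small $\delta$, the map
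\[
X\longmapsto X_0+I_\sigma\pa_q\mathcal N
\]
is a contraction on the ball of radius $R$. Since $\mathcal N=0$ for $q\le0$, integrating the fixed point equation in $q$ gives \eqref{E} and \eqref{R}.

To get smoothness in $q$, fix $m$ and use the norms $\sum_{i\le m}\kappa^i\|\pa_q^iF\|_{(\iota)}/i!$. The inequalities \eqref{alg} hold for them with the same constants. Indeed, $I_q$ is only applied to functions that vanish for $q\le0$, and on those it commutes with $\pa_q$. Take $\kappa=\kappa(m)$ so small that the new norm of $X_0$ is at most $R-1$. Then the same $\delta$ works for every $m$. The fixed points coincide by uniqueness, and they depend smoothly on $\lambda$. Finally, $(j+k)!\le2^{j+k}j!k!$ shows that the series and all their derivatives converge for $\sigma\le\sigma_0=\delta e^{-3}/4$.
\end{proof}

\subsection{The function $\mu$}
Take $\lambda=0$ and $(\sigma,q,\theta)=(0,1,\theta_*)$. At this point $Y\phi=0$, $W=1$, $P_1=y'(\theta_*)$ and $P_2=0$. By \eqref{E} and \eqref{Aform}, $\phi_\sigma=H_*$. So \eqref{gamma} gives
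\[
\gamma=v_0'(1)\,(c\cdot\omega)\,H_*>0 .
\]
Divide \eqref{mu} by the coefficient of $\pa_\sigma$ in $L$, which is $1+O(\sigma)$, and integrate along the curves of $L$ starting from $\sigma=0$. Near $(0,1,\theta_*)$, and for small $|\lambda|$, we obtain
\begin{equation}\label{muform}
\mu=\mathsf p_1\,\mu_0(q,\theta_0)+\mathsf p_2\,\sigma^2,\qquad\theta_0=\theta+O(\sigma),
\end{equation}
with $\mathsf p_1,\mathsf p_2$ smooth and positive and $\theta_0$ smooth. Away from $(1,\theta_*)$ we have $\mu\gtrsim1$ for small $\sigma$. Near that point $|V_q|\ge\frac12$.

If $\lambda\ge0$, then \eqref{mu0} and \eqref{muform} give $\mu\sim d^2$ and $|Z\mu|\lesssim d$, with $\nu=\lambda$ and $q_*=1$. We put $T=\infty$ in this case.

If $\lambda<0$, the minimum of $\mu$ on a time slice lies between $C^{-1}t^{-1}-C|\lambda|$ and $Ct^{-1}-C^{-1}|\lambda|$. So it first vanishes at a time $T\sim1/|\lambda|$. As $t\uparrow T$, $\pa u$ stays bounded, while the maximum of $|\pa_t^2u|=\sigma|V_q|/\mu$ tends to infinity.

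Fix a large $T_1$ and put $T_0=2T_1$. Take $\lambda_0$ so small that $T>5T_0$ for $|\lambda|\le\lambda_0$. By Lemma \ref{Lblow} we have a smooth solution $u$ on $\{q\le3,\ T_1\le t<T\}$, which vanishes for $|x|\ge t$.

\subsection{Filling the interior}\label{fill}
Let $\chi\in C_c^\infty((2,3))$ equal $1$ on $[2.3,2.7]$. Put $w_0=\chi(q)u$, extended by zero. Then $\square w_0-Q(w_0,w_0)=F_1+F_2$, where $F_1$ is supported in $2\le q\le2.3$ and $F_2$ in $2.7\le q\le3$. Let $\zeta$ be smooth, with $\zeta=1$ near $1$ and $\zeta=0$ on $[\frac32,\infty)$. We solve
\[
\square w=Q(w,w)+F_1+\zeta(t/T_1)F_2,\qquad w=w_0\ \text{ for $t$ near }T_1 .
\]
For $2\le q\le3$ we have $W_0=0$, so $W$ and its $Z$-derivatives are $O(\sigma)$. Hence $\tE_8(T_1)^{1/2}\lesssim T_1^{-1/2}$. By Lemma \ref{Lcut}, $\mathcal F_8\lesssim T_1^{-1/2}$ and all $\mathcal F_N$ are finite, uniformly in $\lambda$. For large $T_1$, Lemma \ref{Lsmall} gives $w$ on $[T_1,T)$, with all $\tE_N$ bounded.

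The surface $q=2.6$ is an outgoing characteristic for $w_0$. Outside it, $w$ and $w_0$ solve the same equation with the same data, so they agree there. Thus $w=u$ for $2.3\le q\le2.6$. Keep $u$ outside the surface $q=5/2$, and redefine it as $w$ inside. For $T_0\le t<T$ this is a smooth solution of \eqref{eq}, and its data at $t=T_0$ depend smoothly on $\lambda$.

For $\lambda\ge0$, Lemma \ref{Lgrow} gives (i). For $\lambda<0$ we have already obtained (ii). Rescaling gives the curve $f^\lambda$, with $\|\pa u(2)\|_{L^2\cap L^\infty}\lesssim T_0^{-1/2}$. \qed

\section{Proof of Theorem \ref{T2}}

We work before rescaling. Let $u$ be the solution whose data at $t=T_0$ are those of Section 3 plus a small smooth $h$ supported in $\{|x|\le T_0\}$. Let $q$ be its outgoing optical function, with the same values at $t=T_0$ as for $h=0$.

\subsection{Removing the quadratic terms}
For \eqref{strong},
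\[
G(p)(\xi,\xi)=(1-b\cdot p)\eta(\xi,\xi)-2\eta(p,\xi)(a\cdot\xi).
\]
Introduce the space-time coordinates $x'^i=x^i+a^iu$, where $x^0=t$. A covector $\xi'$ in the new coordinates corresponds to $\xi=\xi'+(a\cdot\xi')p$ in the old ones. In particular $p'=\pa'u=p/(1+a\cdot p)$. Differentiating once more,
\[
\pa_{ij}u=(1+a\cdot p)(\delta_i^k+a^kp_i)(\delta_j^{k'}+a^{k'}p_j)\pa'_{kk'}u .
\]
So $u$ solves $G'^{ij}(\pa'u)\pa'_{ij}u=0$, with
\[
G'(p')(\xi',\xi')=(1-b\cdot p)^{-1}G(p)(\xi,\xi).
\]
The terms linear in $p$ cancel. Taking $\xi'=p'$ gives $\xi=p$. Hence $G'$ satisfies \eqref{geq} and is cubic, and $q$ is still an optical function.

Denote by primes the quantities of Section 2 formed in the new coordinates. Since $u=\sigma W$,
\begin{equation}\label{shear}
\begin{gathered}
\sigma'=\sigma(1+\sigma^3S_1),\qquad\theta'=\theta+\sigma^3S_2,\qquad\phi'=\phi+\sigma S_3,\\
\sigma'W'=\sigma W,\qquad\sigma'V'=\frac{\sigma V}{1+a\cdot p},\qquad\mu'=\mu\,(1+\sigma V\,a\cdot\xi'),
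\end{gathered}
\end{equation}
where $S_1,S_2,S_3$ are smooth functions of $(\sigma,\theta,W)$. The last identity is the time component of the transformation law for $dq$. The inverse relations have the same form, with $-a$ in place of $a$. In the variables $(\log\sigma,q,\theta)$, the change of coordinates is the identity plus $O(\sigma^3)$, together with its derivatives. So bounds on $Z$-derivatives pass from one system to the other, with the loss of at most one derivative. The hypotheses of Lemma \ref{Lgrow} on $\mu$ and $V_q$ pass over as well.

For $h=0$, \eqref{shear} shows that the primed slab solution is smooth up to $\sigma'=0$, with the same profile \eqref{prof}. Take also $\lambda=0$. On the line $(q,\theta')=(1,\theta_*)$ we have $\mu'\sim\sigma'^2$ and $Y\mu'=O(\sigma')$. There \eqref{mu} reads $\pa_{\sigma'}\mu'=\sigma'\gamma'+O(\sigma'^2)$. Therefore
\begin{equation}\label{gpos}
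\gamma'(0,1,\theta_*)>0 .
\end{equation}

From now on we use the new variables and drop the primes, except that $t$ remains the original time. Put $s=\sigma^2$, so that $Y_2=-s\pa_s$ and
\[
t=s^{-1}+\phi-a^0\sigma W .
\]
Divide \eqref{E}, \eqref{R} and \eqref{mu} by $2\sigma$, and mark the new coefficients by hats. Since the equation is cubic, they are still smooth. We get
\begin{align}
&\phi_s+\hat\sB^lY_l\phi-\hat\sC^{ln}Y_l\phi Y_n\phi=\hat\sA,\label{Es}\\
&V_s+\hat\sB^lY_lV+\hat\sC^{ln}(Y_lP_n-Y_l\phi Y_nV)+\hat\sF=0,\label{Rs}\\
&\hat L\mu+\hat\beta\mu=\tfrac12\gamma,\qquad\hat L=\pa_s+\ell^lY_l,\qquad\ell^l=\hat\sB^l-2\hat\sC^{ln}Y_n\phi,\label{mus}
\end{align}
with $\hat\sC^{ln}=\frac12\delta^{ln}+O(\sigma)$.

\subsection{The bootstrap}
We add $\pa_\lambda$, taken at fixed $(s,q,\theta)$, to the fields $Z$. Only multi-indices containing $\pa_\lambda$ at most once are used, also in the norms $|\cdot|_k$. The parameters are chosen in this order: a small $\varepsilon$, a large $M_0\ge25$, a large $T_0$, then $\lambda_0\le\varepsilon$, and last the neighborhood $\mathcal O$.

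On $T_0\le t\le4T_0$, the solution with $h=0$ differs from the profile by $O(T_0^{-1/2})$ in each norm $|\cdot|_k$. By continuous dependence on the data, we can choose $\mathcal O$ so that for $h\in\mathcal O$
\begin{equation}\label{init}
|(\phi,W,V)-(\phi_0,W_0,V_0)|_{2M_0+1}\lesssim T_0^{-1/2},\qquad\mu>0,\qquad T_0\le t\le4T_0 .
\end{equation}
Let $T=T(\lambda,h)$ be the supremum of the times up to which $u$ is smooth, $(s,q,\theta)$ are smooth coordinates on the slab with $\mu>0$, and
\begin{equation}\label{boot}
|(\phi,V)-(\phi_0,V_0)|_{M_0+1}\le\varepsilon .
\end{equation}
Integrating \eqref{Wq} and \eqref{Pq} in $q$ bounds $|(W,P)|_k$ in terms of $|(\phi,V)|_{k+1}$, for $t\ge2T_0$. In particular $W$ and $P$ are within $O(\varepsilon)$ of their values on the profile. Each time slice is a graph $s=S(t,q,\theta,\lambda)$, with
\begin{equation}\label{S}
-S_t\sim t^{-2},\qquad S_q=s^2\mu(1+O(\sigma)),\qquad|S_\theta|+|S_\lambda|\lesssim s^2 .
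\end{equation}
Let $\um(t,\lambda)$ be the minimum of $\mu$ on the slice, and let $\mathcal U=\{|q-1|+|\theta-\theta_*|\le\varepsilon^{1/3}\}$.

\begin{lem}\label{Lmu}
Let $\varepsilon$ be small and $T_0$ large. On $\mathcal U$ we have $\mu_s\sim1$, $\mu_\lambda\sim1$ and $|V_q|\ge\frac12$, and the Hessian of $\mu$ in $(q,\theta)$ is uniformly positive. Outside $\mathcal U$ we have $\mu\gtrsim\varepsilon^{2/3}$. The function $\um$ is locally Lipschitz on $\{t<T\}$, and for some $C_1\ge1$ depending only on the equation and the profile,
\begin{equation}\label{um}
C_1^{-1}t^{-2}\le-\pa_t\um\le C_1t^{-2},\qquad C_1^{-1}\le\pa_\lambda\um\le C_1 .
\end{equation}
\end{lem}

\begin{proof}
All claims about $\mu$ and $V_q$, except the one about $\mu_s$, follow from \eqref{prof}, \eqref{mu0} and \eqref{boot}. On $\mathcal U$ we have $\mu+|Y\mu|\lesssim\varepsilon^{1/3}$, and $\gamma$ differs from the number in \eqref{gpos} by $O(\varepsilon^{1/3}+\sigma)$. So \eqref{mus} gives $\mu_s\sim1$. Since $\um\le2\varepsilon$, the minimum is always attained in $\mathcal U$. Now \eqref{um} follows from \eqref{S}.
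\end{proof}

The following lemma is proved in Section 5.

\begin{lem}\label{Lkey}
There is $M_0$, depending only on the equation and the profile, with the following property. Let $T_0$ be large, independently of $M$, and let $M\ge M_0$. Suppose that $|(\phi,V)|_{M+1}\le B$ on $[T_0,T)$ and $|(\phi,W,V,P)|_{2M}\le B$ on $[T_0,4T_0]$. Then
\[
|\pa_sZ^\alpha(\phi,V)|\le C(M,B)\,(t/\um)^{1/8},\qquad|\alpha|\le M+2,\quad4T_0\le t<T .
\]
\end{lem}

By \eqref{um}, $t^{-2}dt\le-C_1\,d\um$. Hence
\begin{equation}\label{int}
\int_{T_0}^T(t/\um)^{1/8}\frac{dt}{t^2}\le\Bigl(\int_{T_0}^\infty t^{-7/4}dt\Bigr)^{1/2}\Bigl(\int_{T_0}^T\um^{-1/4}\frac{dt}{t^2}\Bigr)^{1/2}\lesssim T_0^{-3/8}.
\end{equation}
Apply Lemma \ref{Lkey} with $M=M_0$. By \eqref{init} and \eqref{boot}, $B$ can be taken independent of $T_0$. Integrating in $s$ improves the right side of \eqref{boot} to $O(T_0^{-3/8})$, which is less than $\varepsilon/2$ for large $T_0$.

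The same integration bounds $|(\phi,V)|_{M_0+2}$. So we may apply the lemma with $M=M_0+1$, and so on. For each $h\in\mathcal O$ we conclude that
\begin{equation}\label{all}
|(\phi,W,V,P)|_k\le C_k\quad\text{on }[T_0,T),\ \text{for all $k$, uniformly in }\lambda .
\end{equation}

For the interior we return to the original coordinates. Let $w=\chi_+(q)u$, where $\chi_+$ equals the function $\chi$ of Section \ref{fill} for $q\le5/2$, and equals $1$ inside this surface. When $h=0$, this is the function $w$ of that section, so $\tE_8(T_0)\lesssim T_0^{-1}$. The same holds for $h\in\mathcal O$, after shrinking $\mathcal O$. By \eqref{boot}, \eqref{all} and Lemma \ref{Lcut}, the source in the equation for $w$ has $\mathcal F_8\lesssim T_0^{-1/2}$ and all $\mathcal F_N$ finite. Lemma \ref{Lsmall} shows that all $\tE_N$ are bounded on $[T_0,T)$.

If $T<\infty$ and $\um$ is bounded below, then $\pa u$ is small and all derivatives of $u$ and $q$ are bounded. The local theory continues them past $T$, which is a contradiction. Therefore
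\begin{equation}\label{dich}
T=\infty,\qquad\text{or}\qquad\um\to0\ \text{ as }t\uparrow T<\infty .
\end{equation}
In the second case $\|\pa^2u\|_\infty\gtrsim\sigma/\um\to\infty$, while $\pa u$ stays bounded. So $T$ is the lifespan.

\subsection{The threshold}
Let $\mathcal O_+$ be the set of $(\lambda,h)$ with $T=\infty$ and $\um(\infty)>0$. Let $\mathcal O_-$ be the set with $T<\infty$. By \eqref{um} and \eqref{dich},
\begin{align*}
(\lambda,h)\in\mathcal O_+&\iff t\,\um(t)>C_1\ \text{ for some }t<T,\\
(\lambda,h)\in\mathcal O_-&\iff t\,\um(t)<C_1^{-1}\ \text{ for some }t<T .
\end{align*}
So both sets are open. By Section 3, $(\pm\lambda_0,0)\in\mathcal O_\pm$. Shrink $\mathcal O$ so that $(\pm\lambda_0,h)\in\mathcal O_\pm$ for all $h\in\mathcal O$. By connectedness, for each $h$ there is $\lambda_*$ such that $(\lambda_*,h)$ lies in neither set. Then $T(\lambda_*)=\infty$ and $\um(t,\lambda_*)\sim1/t$.

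We claim that if $t<T(\lambda_1)$, then for all $\lambda_2>\lambda_1$
\begin{equation}\label{mono}
t<T(\lambda_2)\qquad\text{and}\qquad\um(t,\lambda_2)-\um(t,\lambda_1)\sim\lambda_2-\lambda_1 .
\end{equation}
The set $\{\lambda:T(\lambda)>t\}$ is open. Suppose that it contains $[\lambda_1,\lambda_2)$. By \eqref{um}, $\um(\tau,\lambda)\ge\um(t,\lambda_1)$ for such $\lambda$ and all $\tau\le t$. By continuity this also holds for $\lambda=\lambda_2$ and $\tau<\min\{t,T(\lambda_2)\}$. Then \eqref{dich} gives $T(\lambda_2)>t$. This proves the first part of \eqref{mono}, and the second follows from \eqref{um}.

Put $\nu=\lambda-\lambda_*$. If $\nu>0$, then \eqref{mono} gives $T=\infty$ and $\um(\infty)\sim\nu$. If $\nu<0$, then $T<\infty$, since otherwise \eqref{mono} would give $\um(\infty,\lambda_*)>0$. Letting $t\uparrow T$ in \eqref{mono} gives $1/T\sim\um(T,\lambda_*)\sim|\nu|$. This is (ii). In particular $\lambda_*$ is unique and $\lambda_*(0)=0$. It is continuous in $h$ because $\mathcal O_\pm$ are open.

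It remains to prove (i). Let $\nu\ge0$. By \eqref{all}, \eqref{Es} and \eqref{Rs}, each $\pa_sZ^\alpha(\phi,V)$ is bounded. So $\mu$ converges as $s\to0$ to a smooth function $\mu_\infty(q,\theta)$, with error $O(s)$ in each norm $|\cdot|_k$. By Lemma \ref{Lmu}, $\mu_\infty$ has a unique nondegenerate minimum, at a point $(q_*,\tilde\theta_*)$ which lies well inside $\mathcal U$. The minimum value is comparable to $\nu$, and $\mu-\mu_\infty\sim s$ on $\mathcal U$. Hence $\mu\sim d^2$, where $d$ is centered at this point, and $|\mu_q|+|Y\mu|\lesssim d$. By \eqref{shear} the same holds in the original coordinates. Lemma \ref{Lgrow} gives (i). \qed

\section{Further estimates}

In this section we prove Lemma \ref{Lkey}. Let $N=2M-4$. The symbols $C$ and $O(\cdot)$ refer to constants that depend only on the equation and on $|(\phi,W,V,P)|_3$. By \eqref{boot} they do not depend on $M$ or $B$. The symbols $C_N$ and $O_N(\cdot)$ may also depend on $M$ and $B$. Recall that $|(\phi,W,V,P)|_M\le C_N$.

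\subsection{The commuted system}
Let $2\le k=|\alpha|\le N$, and write $\dot F=Z^\alpha F$. Put
\[
\Phi_k=\sum_{|\alpha'|\le k}|Z^{\alpha'}\phi|,\qquad\cS_k=1+\sum_{|\alpha'|\le k}|Z^{\alpha'}(\phi,W,V,P)| .
\]
The good unknowns are
\[
v=\mu\dot V-V_q\dot\phi,\qquad\pi_l=\dot P_l+\dot VY_l\phi-\dot\phi\,Y_lV .
\]
Since $k\ge2$, the operator $Z^\alpha$ contains one of $\pa_q,Y_1,Y_2$. So \eqref{Wq} gives
\begin{equation}\label{Wdot}
\dot W=O_N(\Phi_k+\cS_{k-1}).
\end{equation}

Apply $Z^\alpha$ to \eqref{Pq}. Apply the same operator, with $Y_2$ replaced by $Y_2-1$, to \eqref{Es} and \eqref{Rs}; note that $\pa_sY_2=(Y_2-1)\pa_s$. In each resulting product, all factors but one carry at most $M-1$ derivatives and are bounded. Keeping the terms of order $k+1$, we obtain
\begin{align*}
&\hat L\dot\phi=O(|\dot V|+|\dot P|)+O_N(\Phi_k+\cS_{k-1}),\\
&\dot V_s+\hat\sB^lY_l\dot V+\hat\sC^{ln}\bigl(Y_l\dot P_n-Y_l\phi Y_n\dot V-Y_l\dot\phi Y_nV\bigr)=O_N(\cS_k),\\
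&\pa_q\dot P_l=\mu Y_l\dot V+\dot\phi_qY_lV-\dot V_qY_l\phi-V_qY_l\dot\phi+O_N(\cS_k).
\end{align*}
In the first line $\dot V$ and $\dot P$ arise only when all derivatives fall on one argument of a coefficient. This is why their constant does not depend on $N$.

By the symmetry of $\hat\sC$, the second line is $\hat L\dot V+\hat\sC^{ln}Y_l\pi_n=O_N(\cS_k)$. Also $\hat L\mu$ and $\hat LV_q$ are $O(1)$, by \eqref{mus} and the $q$-derivative of \eqref{Rs}. Hence
\begin{align}
\hat L\dot\phi&=O(|\dot V|+|\dot P|)+O_N(\Phi_k+\cS_{k-1}),\label{c1}\\
\hat Lv+\mu\hat\sC^{ln}Y_l\pi_n&=O(|\dot V|+|\dot P|)+O_N(\mu\cS_k+\Phi_k+\cS_{k-1}),\label{c2}\\
\pa_q\pi_l-Y_lv&=O_N(\cS_k).\label{c3}
\end{align}
No term on the right has more than $k$ derivatives.

\subsection{The energy estimate}
Put $e=(v^2+\dot\phi^2)/\mu$. Let $\mathsf e_k$ and $\Pi_k$ be the sums of $e$ and of $|\pi|^2$ over $|\alpha|=k$. Since $\mu\le C$,
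\begin{equation}\label{rec}
\begin{gathered}
\mu^{-2}(v^2+\dot\phi^2)+|\dot V|^2+|\dot P|^2\le C(e/\mu+|\pi|^2),\\
\Phi_k^2\le C_N(\mathsf e_k+\cS_{k-1}^2),\qquad\cS_k^2\le C_N(\mathsf e_k/\mu+\Pi_k+\cS_{k-1}^2),
\end{gathered}
\end{equation}
where the last inequality uses \eqref{Wdot}.

Multiply \eqref{c1} by $\dot\phi/\mu$, \eqref{c2} by $v/\mu$, and \eqref{c3} by $-\hat\sC^{ln}\pi_n$, and add. The result is
\[
\pa_sJ^s+\pa_\theta J^\theta+\pa_qJ^q=\mathrm{Err},
\]
where
\[
J^s=\tfrac12(1-s\ell^2)e-s\hat\sC^{2n}\pi_nv,\qquad J^\theta=\tfrac12\ell^1e+\hat\sC^{1n}\pi_nv,\qquad J^q=-\tfrac12\hat\sC^{ln}\pi_l\pi_n,
\]
and
\[
|\mathrm{Err}|\le C(e/\mu+|\pi|^2)+C_N\frac{|v|+|\dot\phi|}{\mu}(\Phi_k+\cS_{k-1})+C_N(|v|+|\pi|)\cS_k .
\]
The second term is at most $e/\mu+C_N(\Phi_k^2+\cS_{k-1}^2)$. For any $\delta>0$, the third is at most $\delta\cS_k^2+C_N\delta^{-1}(e+|\pi|^2)$. Choose $\delta$ small depending on $M$ and $B$, and use \eqref{rec}. This gives
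\begin{equation}\label{err}
\sum_{|\alpha|=k}|\mathrm{Err}|\le C\,\mathsf e_k/\mu+C_N(\mathsf e_k+\Pi_k+\cS_{k-1}^2).
\end{equation}
The constant in the singular term does not depend on $N$.

By \eqref{S}, the flux of $J$ through a time slice has density
\[
j=J^s-S_qJ^q-S_\theta J^\theta=\tfrac12e-\tfrac12s\pi_2v+\tfrac14s^2\mu|\pi|^2+O(\sigma)(e+s^2\mu|\pi|^2).
\]
The form $\frac12x^2-\frac12xy+\frac14y^2$ is positive definite. So $j\sim e+s^2\mu|\pi|^2$ when $T_0$ is large, independently of $N$. Also $-J^q\sim|\pi|^2$, and $J^q=0$ on $q=0$.

For constants $\kappa$ and $K$, define
\[
\mathcal H(t)=\sum_{k=2}^N\kappa^k\sum_{|\alpha|=k}\iint e^{-Kq}j\,dq\,d\theta .
\]
We have $\cS_1\le C$. By \eqref{rec}, we can fix $\kappa$ so small that the terms $C_N\cS_{k-1}^2$ in \eqref{err}, summed with the weights $\kappa^k$, are at most $C_N+\sum_k\kappa^k(\mathsf e_k/\mu+\Pi_k)$.

Now integrate the divergence of $e^{-Kq}J$ over the part of the slab between the times $t_1=4T_0$ and $t$. Time increases as $s$ decreases. The flux through $q=3$ and the term $-Ke^{-Kq}J^q$ therefore appear with the same sign as $\mathcal H(t)$. For large $K$, the latter absorbs all multiples of $\Pi_k$. Since $|ds|\sim t^{-2}dt$,
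\[
\mathcal H(t)+\sum_k\kappa^k\iiint e^{-Kq}\Pi_k\,ds\,dq\,d\theta\le\mathcal H(t_1)+C_N+\int_{t_1}^t\Bigl(\frac C{\um}+C_N\Bigr)\mathcal H\,\frac{d\tau}{\tau^2}.
\]
We have $\mathcal H(t_1)\le C_N/\um(t_1)$. By \eqref{um},
\[
\int_{t_1}^t\frac{d\tau}{\tau^2\um}\le C_1\log\frac{\um(t_1)}{\um(t)} .
\]
Gronwall's inequality and \eqref{rec} now give
\begin{equation}\label{top}
\iiint_{\{T_0\le\tau\le t\}}\cS_N^2\,ds\,dq\,d\theta\le C_N\,\um(t)^{-C_0},
\end{equation}
where $C_0\ge1$ does not depend on $M$ or $B$.

\subsection{Interpolation}
Fix $\lambda$ and $t\ge4T_0$, and let $\Omega$ be the part of the slab between the times $t/2$ and $t$. In the variables $(\log s,q,\theta)$, the fields $Y_2,\pa_q,Y_1$ are coordinate derivatives up to sign. By \eqref{S}, $\Omega$ is a domain of unit size with uniformly Lipschitz boundary. By \eqref{top}, the squared $L^2(\Omega)$ norm of $\cS_N$ in these variables is at most $C_Nt\,\um(t)^{-C_0}$.

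Apply the Gagliardo--Nirenberg inequality in three variables to $(\phi,W,V,P)$ and to its $\lambda$-derivative. We interpolate between the supremum bound at order $M$ and the $L^2$ bound at order $N=2M-4$. This gives, on $\Omega$,
\[
\cS_{M+3}\le C_N\bigl(t\,\um(t)^{-C_0}\bigr)^{\vartheta/2},\qquad\vartheta=\frac3{M-11/2}.
\]
Choose $M_0\ge25$ so that $C_0\vartheta\le\frac14$ for $M\ge M_0$. Then $\cS_{M+3}\le C_N(t/\um)^{1/8}$.

Finally, differentiate \eqref{Es} and \eqref{Rs} at most $M+2$ times. Each product contains at most one factor of order greater than $M$, and that factor is bounded by $\cS_{M+3}$. Hence $|\pa_sZ^\alpha(\phi,V)|\le C_N\cS_{M+3}$ for $|\alpha|\le M+2$. This proves Lemma \ref{Lkey}. \qed

\end{document}
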